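# Quillen's conjecture on the cotangent complex holds for reduced rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Quillen conjectured in 1970 that if the André–Quillen homology of a homomorphism $R\to S$ of Noetherian rings, essentially of finite type, vanishes in all large degrees, then it vanishes above degree two. The case of positive characteristic was settled recently. Working in characteristic zero, we prove that the conjecture holds on a connected component of $\operatorname{Spec}S$ as soon as it holds at one point of that component. It therefore holds, in all characteristics, whenever $S$ is reduced. With no assumption on $S$, we prove that a local surjection satisfying Quillen's hypothesis is quasi-Gorenstein, and we reduce the conjecture to Artinian $S$.

## 1. Introduction

Harper and Hess [HH] study what finiteness of Quillen homology says about an algebra. Their finiteness theorem concerns finiteness in each degree. They point to Turner [T] for the other kind of finiteness, vanishing in all large degrees. There the central problem is a conjecture that Quillen made when he introduced the theory.

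Let $\varphi\colon R\to S$ be a homomorphism of commutative Noetherian rings, with André–Quillen homology $D_n(S|R;-)$. We say that $\varphi$ has *finite AQ-dimension* if $D_n(S|R;-)=0$ for $n\gg0$. Following [AHS], we call $\varphi$ a *quasi-complete intersection* (q.c.i.) *at* $\mathfrak q\in\operatorname{Spec}S$ if $D_n(S|R;\kappa(\mathfrak q))=0$ for all $n\ge3$.

**Conjecture** (Quillen [Q, 5.6]). *If $\varphi$ is essentially of finite type and has finite AQ-dimension, then $D_n(S|R;-)=0$ for all $n\ge 3$.*

### Previous results

The conjecture was known in the following cases.

* $S$ has finite flat dimension over $R$. This is due to Avramov and Halperin [AH] in characteristic zero and to Avramov [A1] in general; see also [T].
* $R$ or $S$ is locally a complete intersection [A1].
* $\varphi$ is surjective and $S$ has finite complete intersection dimension over $R$ (Soto [So]; see [SW] for a variant).
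* $S$ is an algebra retract of $R$ (Avramov and Iyengar [AI]).
* The residue characteristic is positive. Schürg [Sc, Main Theorem] proves that *a surjection of Noetherian local rings of finite AQ-dimension, with residue field of positive characteristic, has $D_n=0$ for $n\geq3$.* He credits Liu with an independent extension of his characteristic two argument to all primes.

The last result rests on homotopy operations that do not exist in characteristic zero. The other four impose a strong hypothesis at every point of $\operatorname{Spec}S$.

### New results

**Theorem A.** *Let $\varphi\colon R\to S$ be a homomorphism of Noetherian rings, essentially of finite type and of finite AQ-dimension. Then the set of primes at which $\varphi$ is q.c.i. is a union of connected components of $\operatorname{Spec}S$.*

*Consequently $D_n(S|R;-)=0$ for all $n\ge3$, provided that each connected component contains one prime $\mathfrak q$ for which $S_{\mathfrak q}$ or $R_{\mathfrak q\cap R}$ is a complete intersection. In particular, Quillen's conjecture holds whenever $S$ is reduced.*

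In the last statement there is no hypothesis on $R$ or on the singularities of $S$. We use [Sc] only at primes of positive residue characteristic. For $\mathbb Q$-algebras the proof is independent of it.

Theorem A follows from a local theorem that assumes nothing beyond finite AQ-dimension. We write $\Sigma$ for the homological shift and $\mu$ for the minimal number of generators.

**Theorem B.** *Let $\varphi\colon R\to S=R/I$ be a surjection of Noetherian local $\mathbb Q$-algebras of finite AQ-dimension, and let $g=\operatorname{grade}I$.*

1. *There is an equivalence $\operatorname{RHom}_R(S,R)\simeq\Sigma^{-g}S$. That is, $\varphi$ is quasi-Gorenstein.*
2. *Suppose $R=Q/J$ and $S=Q/J'$ with $Q$ regular local. For a prime $\mathfrak q\supseteq J'$ put*
$$\delta(\mathfrak q)=\mu(J'_{\mathfrak q})-\mu(J_{\mathfrak q})-g .$$
*Then $\delta(\mathfrak q)$ is non-negative and independent of $\mathfrak q$. It is zero if and only if $\varphi$ is q.c.i. at $\mathfrak q$.*

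Part (1) gives $\operatorname{RHom}_R(k,R)\simeq\Sigma^{-g}\operatorname{RHom}_S(k,S)$, where $k$ is the residue field. Hence $\operatorname{depth}R-\operatorname{depth}S=g$, and $R$ is Gorenstein if and only if $S$ is. These properties were known for q.c.i. maps [AHS], so they were predictions of the conjecture.

We do not prove the full conjecture. It remains open for connected $\mathbb Q$-algebras $S$ that are a complete intersection at no prime. By Theorem A, any counterexample localizes to one with $S$ Artinian.

### Method

To each prime we attach integers $c_2,c_4,\dots$, defined from dg models of $R$ and $S$. Each $c_j$ is a difference of two ranks, so it has no formal semicontinuity. The proof has three steps.

1. An integrality statement over discrete valuation rings shows that no $c_j$ can drop under specialization (Sections 2 and 3).
2. A duality theorem shows that $\sum_j c_j$ is constant (Section 4). Hence each $c_j$ is constant.
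3. The single number $c_2$ detects the q.c.i. property (Section 5).

Several tools come from rational homotopy theory. They are credited where they appear.

## 2. Models and their points

All dg algebras contain $\mathbb Q$, are graded-commutative and non-negatively graded, and have differential of degree $-1$. We write $T[W]$ for an extension of $T$ that is free, as a graded-commutative algebra, on a graded set $W$. A complex $C$ is *bounded* if its homology is bounded, and we put $\sup C=\sup\{i: H_i(C)\neq0\}$.

A *model* over a $\mathbb Q$-algebra $O$ is a dg $O$-algebra $A=O[W]$, where $W$ lies in degrees $\ge1$, is finite in each degree, and satisfies $dW\subseteq (W)$. Let $OW$ be the free graded module on $W$. The linear part of $d$ is a differential $d_1$ on $OW=(W)/(W)^2$. We use the standard fact that a quasi-isomorphism of models over a field induces an isomorphism on $d_1$-homology.

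The first lemma is Sullivan's path space construction; compare [FHT, §15(c)].

**Lemma 2.1.** *A model $A=O[W]$ has an extension $A[\overline W]$, with one variable $\bar w$ of degree $|w|+1$ for each $w\in W$, such that $H(A[\overline W])=O$ and*
$$d\bar w\equiv w-\overline{d_1w}\quad\text{modulo the ideal generated by }W_{<|w|}.$$

*Proof.* Let $C=O[\overline W,\widehat W]$ with $d\bar w=\hat w$, so that $H(C)=O$. On $A\otimes_OC$ let $\sigma$ be the derivation of degree one with $\sigma w=\bar w$ and $\sigma C=0$. Put $\theta=d\sigma+\sigma d$. This derivation commutes with $d$, kills $C$, and satisfies $\theta w=\hat w+\sigma dw$. It strictly lowers the degree carried by the factor $A$, so it is locally nilpotent.

Let $\varepsilon\colon A\otimes C\to C$ send $W$ to zero. Then $\iota=\varepsilon\circ\exp(\theta)|_A$ is a map of dg algebras $A\to C$.

Let $\mathfrak b_j\subseteq C$ be the ideal generated by the elements $\varepsilon\theta u=\hat u+\overline{d_1u}$ with $u\in W_{<j}$. We claim that $\varepsilon\theta^nw\in\mathfrak b_{|w|}$ for $n\ge2$. Write $\sigma dw=\overline{d_1w}+\sum_u\bar u\,p_u$, where each $p_u$ is a polynomial in $W_{<|w|}$ without constant term. Then $\theta^nw=\sum_u\bar u\,\theta^{n-1}p_u$. By the Leibniz rule, $\varepsilon\theta^nw$ lies in the ideal generated by the $\varepsilon\theta^iu$ with $i\ge1$ and $|u|<|w|$. The claim follows by induction on $|w|$.

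Thus $\iota w\equiv\hat w+\overline{d_1w}$ modulo $\mathfrak b_{|w|}$. By induction, $\mathfrak b_j$ is generated by $\iota W_{<j}$, and $C$ is freely generated by $\iota W$ and $\overline W$. So $\iota\colon A\to C$ is the required extension. ∎

A *point* of $A=O[W]$ is a homomorphism of ungraded $O$-algebras $v\colon A\to O$ that kills all elements of odd degree and all boundaries. Equivalently, it is a dg map $A\to O[t]$, $w\mapsto v(w)t^{|w|/2}$, where $|t|=2$ and $dt=0$. We say that $v$ has *order $\ge j$* if $v(W_{<j})=0$, and we write $v_j$ for its restriction to $OW_j$. The augmentation $\varepsilon$ is a point of infinite order.

Let $j\geq 2$ be even and let $\lambda\colon OW_{j-1}\to O$ be linear. Extend $\lambda$ by zero on the other variables to a derivation $\partial_\lambda$ of $A$, and put $\theta_\lambda=d\partial_\lambda+\partial_\lambda d$. This derivation has degree $-j$, so it is locally nilpotent. It commutes with $d$ and satisfies
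$$\theta_\lambda w=0\quad(|w|<j),\qquad \theta_\lambda w=\lambda(d_1w)\quad(|w|=j). \tag{1}$$

**Lemma 2.2.** *If $v$ is a point of order $\ge j$, then so is $v'=v\circ\exp(\theta_\lambda)$. One has $v'_j=v_j+\lambda d_1$, and $v'$ agrees with $v$ on cycles.*

*Proof.* The automorphism $\exp(\theta_\lambda)$ preserves parity and commutes with $d$, so $v'$ is a point. Its order and the formula for $v'_j$ are given by (1). If $z$ is a cycle, then $\theta_\lambda^iz=d(\partial_\lambda\theta_\lambda^{i-1}z)$ is a boundary for $i\ge1$. ∎

The next result is the key step. Over a field it is a form of the Félix–Halperin mapping theorem [FH]. What we need is that no denominators appear over a valuation ring. The nilpotence argument in the proof is of the kind used in Mathew's theory of descendable maps [M].

**Proposition 2.3.** *Let $O$ be a field or a discrete valuation ring, let $A=O[W]$ be a bounded model, and let $j\geq 2$ be even. If $v$ is a point of order $\ge j$, then $v_j=\lambda d_1$ for some $O$-linear map $\lambda\colon OW_{j-1}\to O$.*

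*Proof.* The case of a field $k$ follows from that of $k[[s]]$, by extending scalars and then setting $s=0$. So let $O$ be a discrete valuation ring with uniformizer $s$.

Suppose that $\lambda$ does not exist. Putting $d_1\colon OW_j\to OW_{j-1}$ in diagonal form, we find $w\in OW_j$, $w'\in OW_{j-1}$ and $a\ge0$ with
$$v(w)=s^a,\qquad d_1w=s^{a+1}w'.$$

Regard $v$ as a dg map $A\to O[t]$, and put $P=O[t]\otimes_AA[\overline W]$. This dg algebra is free over $O$ and represents $O[t]\otimes^{L}_AO$. Let $\tau=t^{j/2}$. Since $v$ kills $W_{<j}$, Lemma 2.1 gives
$$d\bar w=s^a\tau-s^{a+1}\overline{w'}\quad\text{in }P.$$
As $P$ is torsion-free, $\overline{w'}$ is a cycle. Call its class $\omega$. Then $s^a\tau=s^{a+1}\omega$ in $H(P)$, and by iteration
$$s^a\tau^r=s^{a+r}\omega^r\quad\text{in }H(P),\ \text{for all }r\ge1. \tag{2}$$

Fix $r$, and let $O_r$, $A_r$, $P_r$ be the reductions of $O$, $A$, $P$ modulo $s^{a+r}$. By (2), the element $\alpha=s^a\tau^r\in O_r[t]$ maps to zero in $H(P_r)$.

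Let $e=\sup A$. Then $\sup A_r\le e+1$. By its Postnikov tower, the dg $A_r$-module $A_r$ is an iterated extension of the $e+2$ modules $\Sigma^iH_i(A_r)$, $0\le i\le e+1$. On each of these, $A_r$ acts through $O_r$.

Apply $O_r[t]\otimes^{L}_{A_r}-$. We find that the dg $O_r[t]$-module $O_r[t]$ is an iterated extension of the $e+2$ modules $P_r\otimes^{L}_{O_r}\Sigma^iH_i(A_r)$. The homology of each is an $H(P_r)$-module, and so is killed by $\alpha$. Hence $\alpha^{e+2}=0$ in $O_r[t]$. This says that $a(e+2)\ge a+r$, which is false for large $r$. ∎

## 3. Semicontinuity

A *finite pair* over $O$ consists of bounded models $E=O[Y]$ and $A=O[Y,X]$, where $E$ is a dg subalgebra of $A$ and $X$ is a finite set. Put $W=Y\sqcup X$. For even $j\geq 2$ define
$$M_j=\bigl\{(\lambda d_1)|_{OX_j}\ :\ \lambda\in\operatorname{Hom}_O(OW_{j-1},O),\ \ \lambda d_1(Y_j)=0\bigr\}\subseteq\operatorname{Hom}_O(OX_j,O).$$
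The formation of $M_j$ commutes with flat base change. When $O$ is a field, we put
$$c_j=\dim M_j=\operatorname{rank}(d_1|_{OW_j})-\operatorname{rank}(d_1|_{OY_j}). \tag{3}$$

**Proposition 3.1.** *Let $E\subseteq A$ be a finite pair over a discrete valuation ring $O$ with uniformizer $s$. Then $M_j$ is a direct summand of $\operatorname{Hom}_O(OX_j,O)$. Consequently, for every even $j$,*
$$c_j(\text{special fibre})\ \ge\ c_j(\text{generic fibre}).$$

*Proof.* Let $\nu=(\lambda d_1)|_{OX_j}\in M_j$, with $\lambda d_1(Y_j)=0$, and suppose that $\nu$ takes values in $sO$. We must show that $\nu\in sM_j$.

Consider the point $v=\varepsilon\circ\exp(\theta_\lambda)$. By Lemma 2.2 it has order $\ge j$, and $v_j=\lambda d_1$.

The derivation $\theta_\lambda$ preserves $E$. By (1) and degree considerations, $\theta_\lambda y$ has no constant term for any $y\in Y$. So $\theta_\lambda$ preserves the ideal $(Y)$, and $v(Y)=0$. Likewise, the constant term of every $\theta_\lambda w$ is divisible by $s$. So $\theta_\lambda$ preserves the ideal $(s,W)$, and $v(X)\subseteq sO$.

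Since $X$ is finite, we can choose $n\ge1$ with $|x|\le n$ for all $x\in X$. Let $O'=O[\rho]/(\rho^n-s)$, a discrete valuation ring. The formula
$$v'(w)=\rho^{-|w|}v(w)\qquad(w\in W)$$
gives elements of $O'$. Since $d$ is homogeneous, it defines a point $v'$ of the bounded model $A\otimes_OO'$. This point has order $\ge j$ and kills $Y$.

Proposition 2.3 now shows that $\rho^{-j}\nu\in M_j\otimes_OO'$. Hence $\nu$ is not part of a basis of the free module $M_j$, that is, $\nu\in sM_j$.

So $M_j$ is a direct summand, and its image modulo $s$ has dimension $\operatorname{rank}M_j$. This rank is $c_j$ of the generic fibre. The image is contained in the space $M_j$ of the special fibre, which proves the inequality. ∎

## 4. Duality over a field

In this section $k$ is a field of characteristic zero and $E=k[Y]$ is a bounded model. For a model $T=k[W]$ obtained from $E$ by adjoining variables, consider the following condition.

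$(*)$ *Every $d_1$-cycle of even degree in $kW$ is $d_1$-homologous to one in $kY$.*

**Lemma 4.1.** *If $T$ satisfies $(*)$, then every homogeneous class in $H_{>0}(T)$ is nilpotent.*

*Proof.* Odd classes square to zero, so let $u$ be a cycle of positive even degree. Let $\mathfrak a$ be the ideal generated by the odd variables and their differentials. It contains all odd elements and all boundaries.

Suppose first that $u$ is nilpotent in $T/\mathfrak a$. Then $u^N=\sum a_i\,dw_i+b$, where the $w_i$ are odd variables, the $a_i$ are even, and $b\in(W_{\rm odd})$. The cycle $u^N-d(\sum a_iw_i)$ lies in $(W_{\rm odd})$, so it is nilpotent. Hence the class of $u$ is nilpotent. This reduction is due to Halperin [H].

Otherwise some prime of $T/\mathfrak a$ avoids $u$. After extending $k$, we obtain a point $v$ with $v(u)\ne0$. Suppose that $v$ has order $\ge j$ with $j$ even, as it does for $j=2$.

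For $w\in W_{j+1}$ we have $v(d_1w)=v(dw)=0$. By Proposition 2.3 applied to $v|_E$, the functional $v_j$ also kills the $d_1$-cycles in $kY_j$. By $(*)$ it kills all $d_1$-cycles in $kW_j$, so $v_j=-\lambda d_1$ for some $\lambda$. Lemma 2.2 gives a point of order $\ge j+2$ with the same value on $u$. Repeating until the order exceeds $|u|$ gives $v(u)=0$, a contradiction. ∎

The next lemma rests on the classical fact that an algebra whose reduced homology is odd behaves like a wedge of spheres; compare [HS].

**Lemma 4.2.** *Let $T$ be a model over $k$, and let $z$ be a cycle of odd degree whose linear part is a $d_1$-boundary. Then $z$ becomes a boundary in a model $T[\Xi]$, where $\Xi$ is a finite set of odd variables.*

*Proof.* Adjoin variables of degrees $3,5,7,\dots$ to kill $H_2,H_4,H_6,\dots$ in turn. We obtain a model $U$ for which $H=H_{>0}(U)$ lies in odd degrees. It suffices to show that $z$ is a boundary in $U$.

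Let $N=k[V]$ be the minimal model of the square-zero algebra $k\oplus H$, so that $d_1=0$ on $kV$. Lemma 2.1 gives $\operatorname{Tor}^N(k,k)=k[\overline V]$. The bar construction of $k\oplus H$ identifies the same graded space with $\bigoplus_n(\Sigma H)^{\otimes n}$, which lies in even degrees. Hence $V$ consists of odd variables.

The quasi-isomorphism $N\to k\oplus H$ kills $(V)^2$. So cycles of $N$ representing a basis of $H$ have independent linear parts, and we may take them to be among the variables $V$. Send them to cycles of $U$ representing the same basis. This assignment extends over the remaining variables by induction on degree, because the obstructions lie in the positive even homology of $U$.

We get a quasi-isomorphism $N\to U$, and hence an isomorphism on $d_1$-homology. Therefore taking linear parts embeds $H_{>0}(U)$ in the $d_1$-homology of $U$. The class of $z$ maps to zero, so it is zero. ∎

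**Lemma 4.3.** *Let $T$ be a dg $\mathbb Q$-algebra.*

1. *Let $B=T[\xi]$ with $|\xi|$ odd. Then $\operatorname{Hom}_T(B,T)\cong\Sigma^{-|\xi|}B$ as dg $B$-modules. If $T$ is bounded, so is $B$. The converse holds if the class of $d\xi$ is nilpotent.*
2. *Let $B=T[x]$ with $|x|\ge2$ even, and suppose that $B$ is bounded. Then $T$ is bounded, $\sup T=\sup B+|x|-1$, and $\operatorname{RHom}_T(B,T)\simeq\Sigma^{|x|-1}B$ as dg $B$-modules.*

*Proof.* (1) The chain map $\partial/\partial\xi\colon B\to T$ freely generates $\operatorname{Hom}_T(B,T)$ over $B$. The complex $B$ is the cone of multiplication by $d\xi$ on $T$, so it is bounded if $T$ is. If $B$ is bounded, this multiplication is injective on $H_i(T)$ for all large $i$. If it is also nilpotent, these groups vanish.

(2) Put $n=|x|$ and $\chi=\partial/\partial x$. There is an exact sequence of dg $T$-modules
$$0\to T\to B\xrightarrow{\ \chi\ }\Sigma^nB\to0 .$$
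Its long exact sequence gives the first two assertions. It also identifies $\operatorname{Hom}_T(B,T)$ with the homotopy fibre of
$$\chi\circ-\ \colon\ \operatorname{Hom}_T(B,B)\to\Sigma^n\operatorname{Hom}_T(B,B),$$
where $B$ acts by precomposition.

Every $T$-linear endomorphism of $B$ is uniquely a series $\sum b_i\chi^i$. Since $\chi$ is a chain map, $\operatorname{Hom}_T(B,B)=\prod_{i\ge0}B\chi^i$ as a complex. Since $B$ is bounded, the inclusion of the subcomplex
$$\mathcal D=\bigoplus_{i\ge0}B\chi^i=\bigoplus_{i\ge0}\chi^iB$$
is a quasi-isomorphism. The subcomplex $\mathcal D$ is stable under the action of $B$ and under $\chi\circ-$. On $\mathcal D$ the latter map is injective, with cokernel $\Sigma^nB$. So the homotopy fibre is $\Sigma^{n-1}B$. ∎

Let $E\subseteq A=E[X]$ be a finite pair over $k$. List $X$ as $x_1,\dots,x_N$, in any order of non-decreasing degree. Call an even variable $x_i$ *effective* if $d_1x_i$ is not in the span of $d_1Y$ and $d_1x_1,\dots,d_1x_{i-1}$. By (3), there are exactly $c_j$ effective variables of degree $j$. Put
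$$\gamma=\sum_{x\in X\text{ odd}}|x|\ -\sum_{x\in X\text{ even}}(|x|+1)\ +\ 2\sum_jc_j. \tag{4}$$
For $E=k$ and $A$ minimal, this is the homologically graded form of Halperin's formula for the formal dimension of an elliptic algebra [H].

**Proposition 4.4.** *For a finite pair over $k$, the following hold.*

1. *If every even variable among $x_1,\dots,x_i$ is effective, then $E[x_1,\dots,x_i]$ is bounded.*
2. *$\operatorname{RHom}_E(A,E)\simeq\Sigma^{-\gamma}A$ as dg $A$-modules.*

*Proof.* We construct models $T_i=E[x_1,\dots,x_i][\Xi_i]$ satisfying $(*)$, where $\Xi_i$ is a finite set of odd variables. Start with $T_0=E$.

If $x_i$ is odd or effective, put $T_i=T_{i-1}[x_i]$. This creates no new $d_1$-cycles of even degree, so $(*)$ persists.

Suppose that $x_i$ is even and not effective. Then the linear part of the cycle $dx_i$ is a $d_1$-boundary in $T_{i-1}$. Lemma 4.2 provides an extension $T'$ of $T_{i-1}$ by finitely many odd variables, and an element $b\in T'$ with $db=dx_i$. Put
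$$T_i=T'[x_i,\xi_i],\qquad d\xi_i=x_i-b .$$
The inclusion $T'\to T_i$ adjoins a contractible pair of variables. It is therefore an isomorphism on homology and on $d_1$-homology. So $(*)$ holds for $T_i$, and also for each stage between $T_{i-1}$ and $T'$.

We have factored $E\to T_N$ into finitely many steps of three kinds:

* adjoining an odd variable whose differential has nilpotent class, by Lemma 4.1 (a variable of degree one has differential zero);
* adjoining an effective variable;
* a quasi-isomorphism.

On the other hand, $T_N=A[\Xi_N]$ is obtained from $A$ by adjoining odd variables, so it is bounded. By Lemma 4.3 and descending induction, every stage of the factorization is bounded. Under the hypothesis of (1) we have $T_i=E[x_1,\dots,x_i]$, which proves (1).

Let $\gamma'=\sum_{\xi\in\Xi_N}|\xi|$. Composing the equivalences of Lemma 4.3 along the factorization gives $\operatorname{RHom}_E(T_N,E)\simeq\Sigma^{-\Gamma}T_N$. The variables $\xi_i$, of degree $|x_i|+1$, occur in quasi-isomorphisms and do not contribute. Hence
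$$\Gamma=\sum_{x\text{ odd}}|x|\ -\sum_{x\text{ effective}}(|x|-1)\ +\ \gamma'\ -\sum_{\substack{x\text{ even,}\\ \text{not effective}}}(|x|+1)\ =\ \gamma+\gamma' .$$

Put $\Omega=\operatorname{RHom}_E(A,E)$. The dg $A$-module $T_N$ is semifree of finite rank, and $\operatorname{Hom}_A(T_N,A)\cong\Sigma^{-\gamma'}T_N$ by Lemma 4.3(1). Therefore
$$\Sigma^{-\Gamma}T_N\simeq\operatorname{RHom}_A(T_N,\Omega)\simeq\Sigma^{-\gamma'}T_N\otimes_A\Omega .$$
Applying $k\otimes^{L}_{T_N}-$ gives $k\otimes^{L}_A\Omega\simeq\Sigma^{-\gamma}k$.

Since $A$ is a finite iterated extension of shifts of $k$, the module $\Omega=A\otimes_A^{L}\Omega$ has finite-dimensional homology. Its minimal semifree resolution then has a single generator, in degree $-\gamma$. This proves (2). ∎

## 5. Proof of Theorem B

Part (1) can be checked after completion, and completion preserves finite AQ-dimension. So we assume throughout that $R=Q/J$ and $S=Q/J'$, where $(Q,\mathfrak n,k)$ is a regular local $\mathbb Q$-algebra.

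Let $R[X]\to S$ be a minimal model of $\varphi$ [A2, §7.2]. In characteristic zero, the cotangent complex is computed by the indecomposables of any free dg algebra resolution [Q, §9]. Thus $X_n$ has $\dim_kD_n(S|R;k)$ elements. So $X$ is finite, and $\varphi$ is q.c.i. at $\mathfrak n$ exactly when $X=X_1\sqcup X_2$. Let $m$ be the number of elements of $X_1$.

Choose a surjective quasi-isomorphism $Q[Y]\to R$, with $Y$ in positive degrees and finite in each degree. Cycles lift along surjective quasi-isomorphisms. So we can lift the differentials of $X$, one degree at a time, to obtain a surjective quasi-isomorphism $Q[Y,X]\to R[X]$.

For any $S$-algebra $O$ put
$$E_O=O\otimes_QQ[Y],\qquad A_O=O\otimes_QQ[Y,X].$$
These are models over $O$, because the differentials of the variables of degree one lie in $J'$. Their homologies are $\operatorname{Tor}^Q(O,R)$ and $\operatorname{Tor}^Q(O,S)$, which are bounded because $Q$ is regular. So $E_O\subseteq A_O$ is a finite pair. For a prime $\mathfrak q\supseteq J'$, let $c_j(\mathfrak q)$ and $\gamma(\mathfrak q)$ be the invariants (3) and (4) for $O=\kappa(\mathfrak q)$.

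We use the following form of Nakayama's lemma. It is proved by forming the Koszul complex on one regular parameter at a time.

(N) *Let $C$ be a complex with finitely generated homology modules over a regular local ring with residue field $\kappa$. If $H_i(\kappa\otimes^{L}C)=0$, then $H_i(C)=0$.*

**Step 1: duality.** Put $\Omega=\operatorname{RHom}_R(S,R)$. Fix $\mathfrak q\supseteq J'$ and let $\kappa=\kappa(\mathfrak q)$. Since $\kappa$ is a perfect $Q_{\mathfrak q}$-module, Proposition 4.4(2) gives
$$\kappa\otimes^{L}_{Q_{\mathfrak q}}\Omega_{\mathfrak q}\ \simeq\ \operatorname{RHom}_{E_\kappa}(A_\kappa,E_\kappa)\ \simeq\ \Sigma^{-\gamma(\mathfrak q)}A_\kappa$$
as dg $A_\kappa$-modules. By (N), $\Omega_{\mathfrak q}$ is bounded.

Applying $\kappa\otimes^{L}_{A_\kappa}-$ gives $\kappa\otimes^{L}_{S_{\mathfrak q}}\Omega_{\mathfrak q}\simeq\Sigma^{-\gamma(\mathfrak q)}\kappa$. Hence
$$\Omega_{\mathfrak q}\simeq\Sigma^{-\gamma(\mathfrak q)}S_{\mathfrak q}.$$
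For $\mathfrak q=\mathfrak n$ this proves part (1), with $\gamma(\mathfrak n)=g$. Localizing that equivalence shows that
$$\gamma(\mathfrak q)=g=\operatorname{grade}I_{\mathfrak q}\qquad\text{for every }\mathfrak q\supseteq J'. \tag{5}$$

**Step 2: constancy.** By (4) and (5), the sum $\sum_jc_j(\mathfrak q)$ does not depend on $\mathfrak q$.

For $\mathfrak q\ne\mathfrak n$, choose a discrete valuation ring $O$ that dominates $Q/\mathfrak q$ and has fraction field $\kappa(\mathfrak q)$. The numbers $c_j$ are unchanged by field extension. So Proposition 3.1, applied to $E_O\subseteq A_O$, gives $c_j(\mathfrak n)\ge c_j(\mathfrak q)$ for all even $j$. The sums agree, and therefore
$$c_j(\mathfrak q)=c_j(\mathfrak n)\qquad\text{for all even }j .$$

The first homology of a model $\kappa[W]$ is $\kappa W_1/d_1(\kappa W_2)$. By (3), this gives
$$\dim H_1(A_\kappa)-\dim H_1(E_\kappa)=m-c_2(\mathfrak q).$$
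These two homology groups are $\operatorname{Tor}^Q_1(\kappa,S)$ and $\operatorname{Tor}^Q_1(\kappa,R)$, of dimensions $\mu(J'_{\mathfrak q})$ and $\mu(J_{\mathfrak q})$. Hence
$$\delta(\mathfrak q)=m-g-c_2(\mathfrak q), \tag{6}$$
and this is independent of $\mathfrak q$.

**Step 3: the criterion.** The hypotheses of the theorem are stable under localization, and by (5) so is $g$. It therefore suffices to prove the remaining assertions at $\mathfrak q=\mathfrak n$.

Choose a subset $X_2'\subseteq X_2$ with $c_2(\mathfrak n)$ elements whose linear differentials in $A_k$ are independent modulo $d_1(kY_2)$. Order $X$ so that $X_1$ and $X_2'$ come first. By Proposition 4.4(1), $E_k[X_1,X_2']$ is bounded. This algebra represents $k\otimes^{L}_QT$, where
$$T=R[X_1,X_2'] .$$
So $T$ is bounded, by (N).

The algebra $R[X_1]$ is the Koszul complex on $m$ generators of $I$, so $\sup R[X_1]=m-g$. Apply Lemma 4.3(2) once for each variable of $X_2'$. Together with (6), this gives
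$$\sup T=m-g-c_2(\mathfrak n)=\delta(\mathfrak n). \tag{7}$$
Since $H_0(T)=S\neq 0$, we get $\delta(\mathfrak n)\ge0$.

If $\delta(\mathfrak n)=0$, then $T$ is a resolution of $S$ with variables only in degrees one and two. Hence $D_n(S|R;-)=0$ for $n\ge3$.

Conversely, suppose that $X=X_1\sqcup X_2$. Then any functional on $kX_2$ extends to a point of $A_k$ that kills $Y$ and $X_1$. By Proposition 2.3, this functional lies in $M_2$. Hence $X_2'=X_2$, so $T=R[X]\simeq S$, and (7) gives $\delta(\mathfrak n)=0$. This proves Theorem B. ∎

## 6. Proof of Theorem A, and consequences

*Proof of Theorem A.* Let $\mathfrak p\subseteq\mathfrak q$ be primes of $S$. We claim that $\varphi$ is q.c.i. at $\mathfrak p$ if and only if it is q.c.i. at $\mathfrak q$.

Write $S_{\mathfrak q}$ as a quotient of a local ring $P$ that is a localization of a polynomial ring over $R$. This does not change $D_n$ for $n\ge2$. Then pass to $\widehat P\to\widehat{S_{\mathfrak q}}$ by flat base change, and choose a prime of $\widehat{S_{\mathfrak q}}$ over $\mathfrak p$.

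If $\kappa(\mathfrak q)$ has characteristic zero, the claim follows from Theorem B(2) and Cohen's structure theorem. If it has positive characteristic, then $\varphi$ is q.c.i. at both primes by [Sc].

Any two points of a connected Noetherian scheme are joined by a finite chain of specializations and generizations. This proves the first assertion.

Now suppose that $S_{\mathfrak q}$ or $R_{\mathfrak q\cap R}$ is a complete intersection. We recall from [A1] why $\varphi$ is then q.c.i. at $\mathfrak q$. We may assume that $\kappa=\kappa(\mathfrak q)$ has characteristic zero.

For a local $\mathbb Q$-algebra $B$ with residue field $\kappa$, the numbers $\dim D_n(\kappa|B;\kappa)$ are the deviations of $B$. They vanish for $n\ge3$ if $B$ is a complete intersection. By Gulliksen [G], $B$ is a complete intersection if they vanish for $n\gg0$.

The Jacobi–Zariski sequence of $P\to S_{\mathfrak q}\to\kappa$ shows that $P$ and $S_{\mathfrak q}$ have the same deviations in large degrees. One of them is a complete intersection, so both are. The same sequence now gives $D_n(S_{\mathfrak q}|P;\kappa)=0$ for $n\ge3$.

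Under the stated proviso, $\varphi$ is therefore q.c.i. at every prime. The cotangent complex is represented by a complex of finitely generated projective modules in non-negative degrees. So its flat dimension is detected at residue fields, and $D_n(S|R;-)=0$ for $n\ge3$.

Finally, if $S$ is reduced, its localizations at minimal primes are fields, so the proviso holds. ∎

**Corollary 6.1.** *Let $\varphi\colon R\to S$ be a homomorphism of Noetherian rings of finite AQ-dimension. Then $D_n(S|R;-)=0$ for $n\ge3$ in each of the following cases.*

1. *$S$ is reduced and excellent. Here $\varphi$ need not be essentially of finite type.*
2. *$\varphi$ is the projection $P/J\to P/J'$, where $J\subseteq J'$ are proper monomial ideals in a polynomial ring $P$ over a field.*

*Proof.* (1) For $\mathfrak q\in\operatorname{Spec}S$, take a Cohen factorization $R_{\mathfrak q\cap R}\to R'\twoheadrightarrow\widehat{S_{\mathfrak q}}$. By [A1, Lemma 1.7],
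$$D_n(S|R;\kappa(\mathfrak q))\cong D_n(\widehat{S_{\mathfrak q}}\,|R';\kappa(\mathfrak q))\qquad(n\ge2).$$
So the surjection has finite AQ-dimension. Its target is reduced, so Theorem A shows that $\varphi$ is q.c.i. at $\mathfrak q$. André's residue field criterion [An, S.29] gives the conclusion.

(2) Polarize $J$ and $J'$ in a common polynomial ring. This gives a surjection $\widetilde R\to\widetilde S$ of reduced rings. The map $\varphi$ is its quotient by a sequence of linear forms that is regular on both rings. By Tor-independent base change, the two maps have the same André–Quillen homology with coefficients in the residue field at the origin.

Apply Theorem A to the localization of $\widetilde R\to\widetilde S$ at the origin. It shows that $\varphi$ is q.c.i. there. Since $\operatorname{Spec}S$ is connected, a second application of Theorem A finishes the proof. ∎

**Remark 6.2.** Sections 2–4 apply to bounded dg algebras, but Theorem A fails for them. Let $B=k[s][u]/(u^2)$ with $|u|=2$. Put $R=B[y]$ with $dy=su$, and $S=R[\xi,x]$ with $d\xi=u$ and $dx=y-s\xi$. Both $R$ and $S\simeq B[\xi]$ are bounded, and $R\to S$ becomes a quasi-isomorphism after inverting $s$. Yet at $s=0$ the cotangent complex has homology in degrees three and four. It is in equation (7) that the proof makes essential use of $R$ and $S$ being ordinary rings.
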